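\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Discretely self-similar blow up]{Discretely self-similar blow up for energy supercritical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solutions of the focusing wave equation
\[ \partial_t^2\psi-\Delta\psi=|\psi|^{p-1}\psi \]
on $\R^{1+3}$ which blow up at a single point and at the self-similar rate, but which are not asymptotically self-similar. In similarity coordinates they are periodic and nonconstant. For every $p>5$ there are infinitely many complex-valued solutions of this kind. For all $p>5$ close to $5$ there is one which is real-valued, smooth and positive. It consists of two concentrating ground states which radiate angular momentum and spiral into each other. In particular, the flow in similarity coordinates has no strict Lyapunov functional in these cases.
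\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is singularity formation for the equation
\begin{equation}\label{eq:main}
\Box\psi:=\partial_t^2\psi-\Delta\psi=|\psi|^{p-1}\psi,\qquad x\in\R^3,
\end{equation}
where $\psi$ is real- or complex-valued. Put $\alpha:=\frac2{p-1}$. If $\psi$ is a solution, then so is $\lambda^{-\alpha}\psi(t/\lambda,x/\lambda)$, and this rescaling multiplies the conserved energy
\[ \int_{\R^3}\Big(\tfrac12|\partial_t\psi|^2+\tfrac12|\nabla\psi|^2-\tfrac1{p+1}|\psi|^{p+1}\Big)dx \]
by $\lambda^{1-2\alpha}$. We work in the energy supercritical range $p>5$, where $\alpha<\frac12$.

A solution which becomes singular at $(T,0)$ is described in the backward lightcone of that point by
\begin{equation}\label{eq:w}
w(\tau,y):=(T-t)^\alpha\psi(t,(T-t)y),\qquad \tau=-\log(T-t),\quad |y|<1.
\end{equation}
The function $w$ obeys an autonomous evolution equation. Bounded orbits correspond to blow up at the self-similar rate (type I), and equilibria correspond to self-similar solutions. The simplest nonzero equilibrium is the constant one, the ODE blow up. Donninger and Sch\"orkhuber \cite{DS14} proved that it is stable under radial perturbations for all $p>3$.

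Any attempt to pass from such local results to a description of all singularities meets the following question. Does a bounded orbit have to approach the set of equilibria? In other words, is type I blow up always asymptotically self-similar? For the heat equation, and for Eq.~\eqref{eq:main} with $p<3$, a Lyapunov functional forces this behavior. We show that in the supercritical range the answer is no.

\begin{theorem}[Main theorem, qualitative version]\label{thm:qual}
For every $p>5$, Eq.~\eqref{eq:main} has complex-valued classical solutions with compactly supported data which blow up at a single point, at the self-similar rate, and for which $w$ is a nonconstant periodic function of $\tau$. If $p$ is sufficiently close to $5$, there is such a solution which is real-valued, has data in $C_c^\infty(\R^3)$, and is smooth and positive in the lightcone.
\end{theorem}

Solutions with periodic $w$ are called \emph{discretely self-similar}. The precise statements are Theorems \ref{thm:real} and \ref{thm:complex} and Corollary \ref{cor} below.

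\subsection{Brief history of the problem}
For the semilinear heat equation, the monotonicity formula of Giga and Kohn \cite{GK85} shows for every $p$ that all limits of a type I solution in similarity coordinates are equilibria. For Eq.~\eqref{eq:main} with $p<3$, a Lyapunov functional was found by Antonini and Merle \cite{AM01}. It underlies the work of Merle and Zaag on the blow up rate and profile \cite{MZ03,MZ07}, see also \cite{Za26}. For $p>3$ it is no longer monotone. We refer to \cite{HZ13,KSV14} for bounds on the rate when $3<p<5$.

For $p>5$, the study of type I blow up has centered on self-similar solutions. The simulations in \cite{BCT04} point to the ODE blow up as the generic one. Its stability was established in \cite{DS14}, and without symmetry in \cite{DS16,Os24,KL26}. Further self-similar profiles are constructed in \cite{BMW07,DD21}, see also \cite{GS21} for higher dimensions. Blow up at faster rates is known for $p=5$ \cite{KST09,Ka26} and for large powers in dimensions $d\geq11$ \cite{Co18}. For $p=5$, a global solution whose profile fails to converge was recently found in \cite{CHS26}.

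Discrete self-similarity became prominent through Choptuik's discovery of echoing in gravitational collapse \cite{Ch93}, see \cite{RT19} for a computer-assisted existence proof. Among semilinear wave equations, it occurs for Tao's specially designed defocusing system \cite{Ta16} and for an equation of wave maps type \cite{GHW}. To our knowledge, no example was known for the focusing power nonlinearity, in any dimension.

\subsection{Outline of the proof}
We look for a profile which rotates rigidly in the coordinates $(\tau,y)$. This ansatz has been considered for the Navier--Stokes equations, see \cite{BT17}. Our starting point is that for $p>5$ the Pohozaev identity rules out localized static solutions, while the kinetic energy of a rotating configuration enters that identity with the opposite sign. A localized lump can therefore be held up by rotation, at a speed close to $\sqrt{(p-5)/(p-1)}$. Since it rotates, it radiates. Since the equation has no preferred scale, it responds by shrinking self-similarly. The picture is that of an inspiraling binary in general relativity \cite{Pe64}. Rigidly rotating point sources of a scalar field were studied in \cite{BHS07}.

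We use two configurations in which the radiation is weak. The \emph{binary} consists of two copies of the ground state of the critical equation and requires $p$ to be close to $5$. Balancing a slightly supercritical power against the interaction of two bubbles is an idea from elliptic theory, due to del Pino, Felmer and Musso \cite{dPFM03}. The \emph{ring} is a thin circular filament with a rapidly winding phase, in the spirit of solutions concentrating on spheres \cite{AMN03}. It exists for all $p>5$.

The profile equation is elliptic near the axis and hyperbolic where the rotation is faster than light. We avoid this change of type by inverting the linear part with the retarded fundamental solution, in weighted supremum norms as in \cite{Jo79}. This also yields regularity across the lightcone. As in \cite{DS14}, we first solve an equation with a finite-dimensional correction and then remove the correction by adjusting parameters. The radiation reaction is far smaller than the error of our approximate solution, so it cannot be read off from an expansion near the core. We extract it from the exact balance of angular momentum.

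\subsection{Notation}
We write $\la x\ra:=1+|x|$, $r:=|x|$, and $B_R$ for the ball of radius $R$ about the origin. The rotation by the angle $\theta$ about the $x_3$-axis is $\mc R_\theta$, and $\partial_\varphi:=x_1\partial_2-x_2\partial_1$. We use the real inner product $(F|G):=\Re\int F\overline G$, and derivatives of functions of a complex variable are real derivatives.

The constructions depend on a small number $\eps$ and on parameters in a compact box. The constants in $\lesssim$, $\simeq$, $O(\cdot)$ depend on neither, and $o(\cdot)$ refers to $\eps\to0$, uniformly in the parameters. A subscript, as in $\lesssim_\eps$, indicates an allowed dependence. Interior $W^{2,q}$ and Schauder estimates are referred to as elliptic estimates.

\subsection{Spiral solutions -- precise results}

\begin{definition}
A \emph{spiral solution of class $C^k$} is a $C^k$ solution of Eq.~\eqref{eq:main} on $(-\infty,1)\times\R^3$ of the form
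\begin{equation}\label{eq:spiral}
\psi^*(t,x)=(1-t)^{-\alpha}\,\Psi\Big(\mc R_{\Omega\log(1-t)}\frac{x}{1-t}\Big),\qquad\Omega>0,
\end{equation}
such that $\partial_\varphi\Psi\not\equiv0$ in $B_1$ and
\begin{equation}\label{eq:symbol}
|\partial_{t,x}^\gamma\psi^*(t,x)|\leq C_\gamma(1-t+|x|)^{-\alpha-|\gamma|},\qquad|\gamma|\leq k.
\end{equation}
\end{definition}

For such a solution, $w(\tau,y)=\Psi(\mc R_{-\Omega\tau}y)$ is periodic and nonconstant.

\begin{theorem}[Main result, real-valued case]\label{thm:real}
There exists $\eps_0>0$ such that for every $p\in(5,5+\eps_0)$, Eq.~\eqref{eq:main} has a positive spiral solution of class $C^\infty$. As $p\to5+$,
\[ \Omega=\big(\tfrac{15}4+o(1)\big)(p-5)^{-5/2}. \]
Moreover, there are $b\simeq(p-5)^4$ and $a=(\frac{16\sqrt3}{\pi}+o(1))(p-5)^{-1}$ such that
\[ \sup_{x\in\R^3}\big|b^\alpha\Psi(bx)-W(x-ae_1)-W(x+ae_1)\big|\to0, \]
where $W(x)=(1+|x|^2/3)^{-1/2}$.
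\end{theorem}

\begin{theorem}[Main result, complex-valued case]\label{thm:complex}
Let $p>5$. For every sufficiently large integer $m$, Eq.~\eqref{eq:main} has a spiral solution of class $C^4$ with $\Psi\circ\mc R_\theta=e^{im\theta}\Psi$. It is of class $C^\infty$ if $p$ is an odd integer.
\end{theorem}

We write $\psi[t]:=(\psi(t,\cdot),\partial_t\psi(t,\cdot))$.

\begin{corollary}\label{cor}
Let $\psi^*$ be one of these solutions.
\begin{enumerate}
\item There is a classical solution on $[0,1)\times\R^3$ whose data are $\psi^*[0]$ times a function in $C_c^\infty(\R^3)$, which equals $\psi^*$ for $|x|\leq1$, and which is bounded for $|x|\geq1$.
\item There are $\beta>0$ and a Lipschitz manifold of finite codimension in $H^2\times H^1(B_1)$, passing through $\psi^*[0]$, with the following property. For data on this manifold, the solution $\psi$ exists in the whole lightcone $|x|<1-t$, $t\geq0$, and
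\[ (1-t)^\alpha\big\|(\psi-\psi^*)(t,(1-t)\,\cdot\,)\big\|_{H^2(B_1)}\leq C(1-t)^\beta. \]
\end{enumerate}
\end{corollary}

\begin{remark}
A monotone quantity is constant along a periodic orbit. Hence, in the cases covered above, no functional of $(w,\partial_\tau w)$ decreases strictly along all nonstationary orbits. Our solutions are not radial, and we do not expect them to be stable. We do not know whether real-valued examples exist for all $p>5$, or whether radial examples exist.
\end{remark}

\subsection{Integral formulation in rotating similarity coordinates}
It is convenient to give the core of the profile unit size and to let the blow up time $1/b$ be large. For $\omega>0$ and $0\leq b\leq\omega$ set
\[ \ell(t):=1-bt,\qquad\theta(t):=\omega\int_0^t\frac{ds}{\ell(s)},\qquad
F^{[s]}(t,x):=\ell(t)^{-s}F\Big(\frac{\mc R_{-\theta(t)}x}{\ell(t)}\Big) \]
on $\{bt<1\}$. The chain rule gives $\Box U^{[\alpha]}=(PU)^{[\alpha+2]}$, where
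\begin{equation}\label{eq:P}
\begin{split}
P:=-\Delta+\omega^2\partial_\varphi^2&-b\omega(2x\cdot\nabla+2\alpha+1)\partial_\varphi\\
&+b^2(x\cdot\nabla+\alpha+1)(x\cdot\nabla+\alpha).
\end{split}
\end{equation}
Since $p\alpha=\alpha+2$, we have to solve $PU=|U|^{p-1}U$ with $b>0$. The rescaled solution $b^{-\alpha}U^{[\alpha]}(t/b,x/b)$ then has the form \eqref{eq:spiral} with
\begin{equation}\label{eq:rescale}
\Psi(y)=b^{-\alpha}U(y/b),\qquad\Omega=\omega/b.
\end{equation}

Let
\[ Eh(t,x):=\frac1{4\pi}\int_{\R^3}\frac{h(t-|x-y|,y)}{|x-y|}\,dy \]
be the retarded solution of $\Box u=h$, and put $\nu(t,x):=\ell(t)+|x|$. The function $\ell$ is nonincreasing and $0<\alpha<1$. Therefore
\begin{equation}\label{eq:crude}
E(\nu^{-\alpha-2})(t,x)\leq\int\frac{(\ell(t)+|y|)^{-\alpha-2}}{4\pi|x-y|}\,dy\lesssim\nu(t,x)^{-\alpha}.
\end{equation}
For $F=O(\la x\ra^{-\alpha-2})$ we may thus define
\[ \mc KF:=E(F^{[\alpha+2]})(0,\cdot). \]
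The operator $\mc K$ preserves positivity and commutes with $\mc R_\theta$ and with the reflection of $x_3$. By dominated convergence, $\mc KF$ is continuous in $(x,\omega,b)$ if $F$ is continuous. We have $\ell(t_0+\ell(t_0)t)=\ell(t_0)\ell(t)$ and $\theta(t_0+\ell(t_0)t)=\theta(t_0)+\theta(t)$. Together with the covariance of $E$ under translations, rotations and dilations, this gives $E(F^{[\alpha+2]})=(\mc KF)^{[\alpha]}$. In particular,
\[ P\mc KF=F \]
in the sense of distributions. The equation that we are going to solve is $U=\mc K(|U|^{p-1}U)$.

\section{Linear perturbation theory}

We now introduce the two configurations. They are treated together up to the final choice of the parameters.

\subsection{The configurations and the function spaces}
In each case we specify parameters, a core $\Sigma\subset\R^3$, a class of \emph{symmetric} functions, and two weights $\varrho,\sigma$. We write $d:=\operatorname{dist}(\cdot,\Sigma)$.

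\medskip
\noindent\emph{The binary.} Let $p=5+\eps$ and $f(z):=|z|^p$ for $z\in\R$. The parameters are $(a_0,v_0,\Omega_0)\in[8,9]\times[\frac14,1]\times[3,4]$, and
\[ a:=a_0\eps^{-1},\qquad v:=v_0\eps^{1/2},\qquad\omega:=v/a,\qquad b:=\omega\eps^{5/2}/\Omega_0. \]
Thus $\omega\simeq\eps^{3/2}$ and $b\simeq\eps^4$. Let $\xi:=ae_1$, $\Sigma:=\{\pm\xi\}$, and $\delta:=\frac1{10}$. A function is symmetric if it is real-valued, invariant under $\mc R_\pi$, and even in $x_3$. Its \emph{local picture} is $\check U(z):=U(\xi+z)$, $z\in\R^3$. The weights are
\[ \varrho:=\la d\ra^{-1}(1+b|x|)^{1-\alpha},\qquad\sigma:=\la d\ra^{-4}(1+b|x|)^{2-\alpha}. \]

\medskip
\noindent\emph{The ring.} Fix $p>5$, on which all constants may depend, and let $f(z):=|z|^{p-1}z$ for $z\in\mathbb C$. Fix $0<v_-<\sqrt{(p-5)/(p-1)}<v_+<1$. Choose $\delta\in(0,\frac1{10}]$ such that
\begin{equation}\label{eq:delta}
(1+3\delta)^{-2}-v^2\geq\tfrac34(1-v^2)\quad\text{for }v\in[v_-,v_+],
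\end{equation}
and put $\kappa:=\frac18\delta(1-v_+^2)^{1/2}$. Let $\eps=1/m$ with $m\in\mathbb N$. The parameters are $(v,b)\in[v_-,v_+]\times[0,e^{-\kappa m}]$, and
\[ a:=m\sqrt{1-v^2},\qquad\omega:=v/a. \]
The core is the circle $\Sigma:=\{|x|=a,\ x_3=0\}$. A function is symmetric if it is even in $x_3$ and $U\circ\mc R_\theta=e^{im\theta}U$. Its local picture is $\check U(z):=U(a+z_1,0,z_2)$, $z\in\R^2$. The weights are
\[ \varrho:=e^{-d/2}+e^{-\kappa m}\la x\ra^{-\alpha},\qquad\sigma:=e^{-d}+e^{-2\kappa m}\la x\ra^{-\alpha-2}. \]
By the choice of $\kappa$,
\begin{equation}\label{eq:kappa}
e^{-d/2}\lesssim e^{-2\kappa m}\la x\ra^{-\alpha-2}\quad\text{for }d\geq\delta a.
\end{equation}

\medskip
In both cases, $\mc X$ and $\mc Y$ denote the real Banach spaces of continuous symmetric functions with the norms
\[ \|U\|_{\mc X}:=\sup|U|/\varrho,\qquad\|F\|_{\mc Y}:=\sup|F|/\sigma. \]
We have $\varrho\lesssim_\eps\la x\ra^{-\alpha}$ and $\sigma\lesssim_\eps\la x\ra^{-\alpha-2}$. Furthermore,
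\begin{equation}\label{eq:weights}
\varrho^p\lesssim(\la d\ra^{-1}+\eps^4)\,\sigma\ \text{ on }\R^3,\qquad
\varrho=o(1)\la x\ra^{-\alpha}\ \text{ on }\{d\geq\delta a\}.
\end{equation}
For the ring this is immediate. For the binary, use $\varrho^p/\sigma=[\la d\ra^{-1}(1+b|x|)]^{p-4}$ and $|x|\leq d+a$.

A symmetric function on $\{d<3\delta a\}$ is determined by its local picture on $\{|z|<3\delta a\}$, which is even in the last variable. In the local picture, $P$ becomes an operator $\check P$. As $\eps\to0$, its coefficients converge in $C^\infty_{\rm loc}$ to those of
\[ P_\infty:=-\Delta\ \text{ on }\R^3\ \text{(binary)},\qquad P_\infty:=-\Delta+1\ \text{ on }\R^2\ \text{(ring)}. \]
Indeed, for the binary $a\omega\to0$ and $ab\to0$, while for the ring
\begin{equation}\label{eq:Pring}
\check P=-\Delta-\frac{\partial_1}{a+z_1}+\frac{(1+z_1/a)^{-2}-v^2}{1-v^2}+\text{terms with a factor }b.
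\end{equation}
Likewise, $\check\varrho$ converges locally to $\varrho_\infty:=\la z\ra^{-1}$ and $\varrho_\infty:=e^{-|z|/2}$, respectively.

Let $f_\infty(z):=|z|^5$ for the binary and $f_\infty:=f$ for the ring. The equation $P_\infty W=f_\infty(W)$ has a positive radial solution. For the binary we take $W=(1+|z|^2/3)^{-1/2}$. For the ring we take the ground state, which is $O(e^{-|z|})$. We use the following nondegeneracy results, see \cite{BE91} for the first case and \cite{Kw89,CGNT07} for the second. The solutions $\phi=O(\varrho_\infty)$ of
\[ L_\infty\phi:=P_\infty\phi-f_\infty'(W)\phi=0 \]
which are even in the last variable are the real linear combinations of
\[ \tfrac12W+z\cdot\nabla W,\ \partial_1W,\ \partial_2W\ \text{ (binary)},\qquad iW,\ \partial_1W\ \text{ (ring)}. \]
We call these functions $Z_j$.

Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put $\zeta:=\chi(d/(\delta a))$ and $\tilde Z_j:=\chi(|z|)Z_j$. The matrix $(\tilde Z_j|Z_k)$ is diagonal and invertible. For $\phi\in\mc X$, let $\Pi\phi$ be the symmetric function supported in $\{d\leq2\}$ which is given near the core by
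\[ (\Pi\phi)^{\vee}=\sum_j(\check\phi|\tilde Z_j)\tilde Z_j. \]

\subsection{Bounds for the retarded potential}

\begin{lemma}\label{lem:K}
For small $\eps$ we have $\|\mc KF\|_{\mc X}\lesssim\|F\|_{\mc Y}$. For the binary, more precisely,
\begin{equation}\label{eq:Kbin}
\mc K\sigma\lesssim\varrho\lesssim\mc K\mathbf 1_{\{d<1\}}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The binary.} Since $ab\leq1$, we have $\sigma\lesssim\sigma_++\sigma_-$ with
\[ \sigma_\pm(y):=\la y\mp\xi\ra^{-4}(1+b|y\mp\xi|)^{2-\alpha}. \]
The curve $\xi(t):=\ell(t)\mc R_{\theta(t)}\xi$ has speed at most $a(\omega+b)\leq\frac12$, and
\[ \sigma_+^{[\alpha+2]}(t,y)=\frac{(\ell+b|z|)^{2-\alpha}}{(\ell+|z|)^4},\qquad z=y-\xi(t). \]
Fix $x$. The map $y\mapsto z=y-\xi(-|x-y|)$ differs from the identity by a $\frac12$-Lipschitz map. It is therefore a bi-Lipschitz bijection of $\R^3$, and it sends $x$ to $x':=x-\xi$. On the cone $t=-|x-y|$ we thus have $|x-y|\simeq|x'-z|$ and $\ell\simeq1+b|x'-z|$. With $L:=1+b|x'|$ it follows that $\ell+|z|\simeq L+|z|$ and $\ell+b|z|\lesssim L+b|z|$. Hence
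\begin{align*}
\mc K\sigma_+(x)&\lesssim\int\Big[\frac{L^{2-\alpha}}{(L+|z|)^4}+\frac{b^{2-\alpha}}{(L+|z|)^{2+\alpha}}\Big]\frac{dz}{|x'-z|}\\
&\lesssim\frac{L^{1-\alpha}}{L+|x'|}+\frac{b^{2-\alpha}}{(L+|x'|)^\alpha}.
\end{align*}
The first term dominates because $b(L+|x'|)\lesssim L$, and it is comparable to $\la x'\ra^{-1}(1+b|x|)^{1-\alpha}$. The same holds for $\sigma_-$, which proves the upper bound.

If $c>0$ is a small constant, then $|z|\leq cL$ implies $|z|<\ell\simeq L$. Therefore
\[ \mc K\mathbf 1_{\{|\cdot-\xi|<1\}}(x)\gtrsim\int_{|z|\leq cL}\frac{L^{-\alpha-2}}{|x'-z|}\,dz\gtrsim\frac{L^{1-\alpha}}{L+|x'|}. \]
Adding the corresponding estimate for $-\xi$ gives the lower bound.

\emph{The ring.} Let $\|F\|_{\mc Y}\leq1$ and $F_1:=Fe^{-d}/\sigma$. Then $|F_1|\leq e^{-d}$ and $|F-F_1|\leq e^{-2\kappa m}\la x\ra^{-\alpha-2}$. Consider the disc $|z|<3\delta a$. By \eqref{eq:delta} and \eqref{eq:Pring}, the operator $\check P$ is there the sum of $-\Delta+V$, where $\frac34\leq V\lesssim1$, and a second order operator whose coefficients are $O(1/m)$ in $C^1$. By the Lax--Milgram lemma, $\check P\phi=\check F_1$ has a unique solution in $H^1_0$ of the disc, and it is even in $z_2$. We test the equation with $e^{|z|}\phi$. The form $s^2-st+\frac34t^2$ is positive definite, so
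\[ \int e^{|z|}\big(|\nabla\phi|^2+|\phi|^2\big)\lesssim\int e^{|z|}|\check F_1|^2\lesssim1. \]
Elliptic estimates on unit discs give $|\phi|+|\nabla\phi|\lesssim e^{-|z|/2}$ for $|z|\leq2\delta a$.

Let $\Phi$ be $\zeta$ times the symmetric function with local picture $\phi$. By \eqref{eq:kappa},
\[ |\Phi|\lesssim e^{-d/2},\qquad|F-P\Phi|\lesssim e^{-2\kappa m}\la x\ra^{-\alpha-2}. \]
We claim that $\mc KP\Phi=\Phi$. For $h:=\chi(-t/N)\Phi^{[\alpha]}$ we have $E\Box h=h$. The terms in $\Box h$ where a derivative falls on $\chi$ are supported in $\{-2N\leq t\leq-N,\ |x|\leq2a\ell(t)\}$. Since $ab$ is small, this set misses the surface of the backward lightcone of every point in a given compact set, once $N$ is large. The claim follows. Finally, $\mc KF=\Phi+\mc K(F-P\Phi)$, and \eqref{eq:crude} completes the proof.
\end{proof}

We will use two observations about sequences $\eps_n\to0$, with arbitrary parameters.
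\begin{itemize}
\item[(A)] If $\|F_n\|_{\mc Y}\lesssim1$, then a subsequence of the local pictures of $\mc KF_n$ converges in $C^1_{\rm loc}$, and the limit is $O(\varrho_\infty)$. This follows from Lemma \ref{lem:K}, the identity $P\mc KF_n=F_n$, and elliptic estimates.
\item[(B)] If $|F_n|\lesssim(\la d\ra^{-1}+\eps_n^4)\sigma$ and $\check F_n\to0$ locally uniformly, then $\|F_n\|_{\mc Y}\to0$. To see this, consider $d\leq M$ and $d\geq M$ separately for large $M$.
\end{itemize}

\subsection{The approximate solution -- invertibility of the linearization}
Let $F_0$ be $\zeta$ times the symmetric function with local picture $f_\infty(W)$, and put
\[ U_0:=\mc KF_0. \]
Then $|F_0|\lesssim\la d\ra^{-1}\sigma$ and $\|U_0\|_{\mc X}\lesssim1$. Every limit of $\check U_0$ provided by (A) is a decaying solution of $P_\infty\phi=f_\infty(W)$ and hence equals $W$. Together with \eqref{eq:weights} and (B), this shows
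\begin{equation}\label{eq:approx}
\check U_0\to W\ \text{ locally uniformly},\qquad\|f(U_0)-F_0\|_{\mc Y}=o(1).
\end{equation}

\begin{lemma}\label{lem:L}
Let $A:=f'(U_0)-\Pi$. For small $\eps$, the operator $\mc L:=1-\mc KA$ is invertible on $\mc X$, and $\|\mc L^{-1}\|\lesssim1$.
\end{lemma}

\begin{proof}
By \eqref{eq:weights},
\begin{equation}\label{eq:A}
|A\phi|\lesssim(\la d\ra^{-1}+\eps^4)\,\sigma\,\|\phi\|_{\mc X}.
\end{equation}
Suppose that $\eps_n\to0$, $\|\phi_n\|_{\mc X}=1$, and $\|\mc L\phi_n\|_{\mc X}\to0$. By (A), a subsequence of $\check\phi_n$ converges locally uniformly to some $\phi=O(\varrho_\infty)$, and
\[ L_\infty\phi+\sum_j(\phi|\tilde Z_j)\tilde Z_j=0. \]
We test this with $Z_k$. The boundary terms at infinity vanish, since elliptic estimates give $\nabla\phi=O(|z|^{-2})$ for the binary and exponential decay for the ring. We obtain $(\phi|\tilde Z_k)=0$ for all $k$. So $L_\infty\phi=0$, and nondegeneracy yields $\phi=0$. Now (B) gives $\|A\phi_n\|_{\mc Y}\to0$, whence $\|\phi_n\|_{\mc X}\to0$. This contradiction proves $\|\phi\|_{\mc X}\lesssim\|\mc L\phi\|_{\mc X}$.

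For surjectivity, write
\[ A\mc K=\chi(d/M)A\mc K+(1-\chi(d/M))A\mc K. \]
If $M$ is large and $\eps$ is small, the second operator has norm at most $\frac12$ on $\mc Y$ by \eqref{eq:A}. The first one is compact by elliptic estimates. Hence $1-A\mc K$ is Fredholm of index zero. It is injective because $\mc L$ is, and so it is invertible. The equation $\mc L\phi=h$ is then solved by $\phi=h+\mc K(1-A\mc K)^{-1}Ah$.
\end{proof}

\section{Nonlinear perturbation theory}

\subsection{Existence for the corrected equation}
We first solve
\begin{equation}\label{eq:corr}
U=\mc K\big(f(U)+H\big),\qquad H:=-\Pi(U-U_0).
\end{equation}

\begin{lemma}\label{lem:exist}
There is $\delta_0>0$ such that, for small $\eps$ and all parameters, Eq.~\eqref{eq:corr} has exactly one solution with $\|U-U_0\|_{\mc X}\leq\delta_0$. It satisfies $\|U-U_0\|_{\mc X}=o(1)$.
\end{lemma}

\begin{proof}
Put $U=U_0+\phi$ and $N(\phi):=f(U_0+\phi)-f(U_0)-f'(U_0)\phi$. Then \eqref{eq:corr} is equivalent to
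\[ \phi=\mc L^{-1}\mc K\big(f(U_0)-F_0+N(\phi)\big). \]
Since $|f''(z)|\lesssim|z|^{p-2}$ and $\varrho^p\lesssim\sigma$, we have
\[ \|N(\phi_1)-N(\phi_2)\|_{\mc Y}\lesssim(\|\phi_1\|_{\mc X}+\|\phi_2\|_{\mc X})\|\phi_1-\phi_2\|_{\mc X} \]
on the unit ball of $\mc X$. The assertion follows from Lemmas \ref{lem:K} and \ref{lem:L}, Eq.~\eqref{eq:approx}, and the contraction mapping principle.
\end{proof}

From now on, $U$ and $H$ refer to this solution. Near the core, $\check H=\sum c_j\tilde Z_j$ with real coefficients $c_j=o(1)$, and $\check U\to W$ locally uniformly. For the binary, $H=0$ implies
\begin{equation}\label{eq:pos}
U=\mc K(|U|^p)\geq\mc K(\zeta|U|^p)\gtrsim\varrho\gtrsim_\eps\la x\ra^{-\alpha}
\end{equation}
by \eqref{eq:Kbin}.

\subsection{Regularity and dependence on the parameters}

\begin{lemma}\label{lem:reg}
Let $\eps$ be small and $n(t,x):=\ell(t)+b|x|$. Then $u:=U^{[\alpha]}$ is of class $C^4$, and
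\begin{equation}\label{eq:reg}
|\partial^\gamma_{t,x}u|\lesssim_{\eps,\gamma}n^{-|\gamma|}\nu^{-\alpha}
\end{equation}
for $|\gamma|\leq4$. For the ring with $p$ an odd integer, and for the binary with $H=0$, the function $u$ is smooth and \eqref{eq:reg} holds for all $\gamma$. For fixed $\eps$, the functions $U$ and $H$ depend continuously on the parameters in $C^1_{\rm loc}(\R^3)$.
\end{lemma}

\begin{proof}
Let $k_*:=\infty$ in the two special cases and $k_*:=5$ otherwise. The principal symbol of $P$ is
\begin{equation}\label{eq:symb}
|\eta|^2-\big((bx-\omega e_3\times x)\cdot\eta\big)^2,
\end{equation}
so $P$ is elliptic near the support of $\zeta$. By elliptic regularity, and by \eqref{eq:pos} for the binary with $H=0$, the compactly supported function
\[ G:=\zeta f(U)+H \]
is of class $C^{k_*}$, with bounds that are uniform in the parameters. Define
\[ u_0:=0,\qquad u_{j+1}:=E\big(G^{[\alpha+2]}+(1-\zeta^{[0]})f(u_j)\big). \]
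The function $u$ is a fixed point of this iteration. By \eqref{eq:weights}, we have $|u|\leq\eta_0\nu^{-\alpha}$ on the support of $1-\zeta^{[0]}$, where $\eta_0=o(1)$. From \eqref{eq:crude} and induction we get $|u_j-u|\leq2^{-j}\eta_0\nu^{-\alpha}$ everywhere for $j\geq1$.

For $i\leq k_*$ and $j\geq1$ we have $|f^{(i)}(u_j)|\lesssim_{\eps,i}\nu^{-\alpha(p-i)}$. This is clear if $i\leq5$ or if $f$ is a polynomial. For the binary with $H=0$ it follows from $u_j\geq u_1\gtrsim_\eps\nu^{-\alpha}$, see \eqref{eq:pos}.

Next, $n$ is nondecreasing along past-directed light rays. Hence \eqref{eq:crude} gives
\[ E(n^{-k}\nu^{-\alpha-2})\leq Cn^{-k}\nu^{-\alpha} \]
with $C$ independent of $k$. On the supports of $G^{[\alpha+2]}$ and $\zeta^{[0]}$ we have $\ell\simeq_\eps n\simeq_\eps\nu$, and each derivative of these two functions costs a factor $\ell^{-1}$. Let $M_{j,k}$ be the supremum of $n^k\nu^\alpha|\partial^\gamma u_j|$ over $|\gamma|=k$ and all $(t,x)$. Let $k\leq k_*$ and assume that $\sup_jM_{j,i}<\infty$ for $i<k$. Derivatives commute with $E$, and the only term of top order is $(1-\zeta^{[0]})f'(u_j)\partial^\gamma u_j$. Therefore
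\[ M_{j+1,k}\leq C\eta_0^{p-1}M_{j,k}+C_{\eps,k}, \]
with $C$ independent of $k$ and $\eps$. It follows that $\sup_jM_{j,k}\lesssim_{\eps,k}1$. The Arzel\`a--Ascoli theorem yields the stated regularity and \eqref{eq:reg}.

Finally, take a convergent sequence of parameters. By \eqref{eq:reg}, a subsequence of the corresponding solutions converges in $C^1_{\rm loc}$. By dominated convergence, the limit solves \eqref{eq:corr} for the limiting parameters, and it lies in the closed ball of Lemma \ref{lem:exist}. Uniqueness now gives continuity.
\end{proof}

\subsection{Balance laws}
Put $R:=1/(10\omega)$ for the binary and $R:=2a$ for the ring.

\begin{lemma}\label{lem:grad}
On $B_{2R}$ and for $k\leq2$, we have $|\nabla^kU|\lesssim\la d\ra^{-1-k}$ for the binary and $|\nabla^kU|\lesssim\varrho$ for the ring. In both cases, $\check U\to W$ in $C^2_{\rm loc}$.
\end{lemma}

\begin{proof}
For the binary, $P$ is uniformly elliptic on $B_{5R/2}$ by \eqref{eq:symb}. There we have $|U|\lesssim\la d\ra^{-1}$ and $|PU|\lesssim\la d\ra^{-5}$. Given $x\in B_{2R}$, rescale the ball of radius $\la d(x)\ra/10$ about $x$ to unit size. The coefficients of the rescaled operator are bounded together with their derivatives. The $W^{2,q}$ estimate bounds the gradient, and the Schauder estimate for $PU=f(U)+H$ then bounds the rescaled $C^{2,1/2}$ norm.

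For the ring, replace $\partial_\varphi$ by $im$ in \eqref{eq:P}. The resulting operator is uniformly elliptic on $B_{3R}$ with bounded coefficients, and we argue in the same way on unit balls. The convergence follows from the $C^{2,1/2}$ bounds.
\end{proof}

Let $\Lambda:=\frac12+x\cdot\nabla$ and
\[ I:=\int_{B_R}\big(|U|+r|\nabla U|+r^2|\nabla^2U|\big)\big(|U|+r|\nabla U|\big)\,dx. \]

\begin{lemma}\label{lem:balance}
We have
\begin{equation}\label{eq:poho}
\begin{split}
(H|\Lambda U)={}&\omega^2\int_{B_R}|\partial_\varphi U|^2-\frac{p-5}{2(p+1)}\int_{B_R}f(U)\overline U+O(b\omega I)\\
&+O\Big(\int_{\partial B_R}\big(R|\nabla U|^2+|U||\nabla U|+R|U|^{p+1}\big)\Big)
\end{split}
\end{equation}
and
\begin{equation}\label{eq:ang}
\begin{split}
(H|\partial_\varphi U)={}&2(1-\alpha)b\omega\int_{B_R}|\partial_\varphi U|^2-\Re\int_{\partial B_R}\partial_rU\,\overline{\partial_\varphi U}\\
&-b\omega R\int_{\partial B_R}|\partial_\varphi U|^2+O(b^2I).
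\end{split}
\end{equation}
If $b=0$, then \eqref{eq:ang} also holds for all larger radii.
\end{lemma}

\begin{proof}
We test $H=PU-f(U)$ on $B_R$, first with $\Lambda U$. The Laplacian contributes only the boundary term
\begin{equation}\label{eq:bdry}
-\int_{\partial B_R}\Big(R|\partial_rU|^2-\tfrac R2|\nabla U|^2+\tfrac12\Re(\overline U\partial_rU)\Big).
\end{equation}
The operators $\partial_\varphi$ and $\Lambda$ commute. So the term $\omega^2\partial_\varphi^2U$ contributes
\[ \omega^2\int_{B_R}|\partial_\varphi U|^2-\tfrac12\omega^2R\int_{\partial B_R}|\partial_\varphi U|^2. \]
The nonlinearity has the primitive $f(U)\overline U/(p+1)$. Up to a boundary term, it contributes $-(\frac12-\frac3{p+1})\int f(U)\overline U$. Since $\omega R\lesssim1$ and $b\leq\omega$, we obtain \eqref{eq:poho}.

Now test with $\partial_\varphi U$. The terms $f(U)$ and $\omega^2\partial_\varphi^2U$ give total $\varphi$-derivatives, and the Laplacian gives the second term in \eqref{eq:ang}. For the mixed term in \eqref{eq:P} we use
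\[ \int_{B_R}x\cdot\nabla|\partial_\varphi U|^2=-3\int_{B_R}|\partial_\varphi U|^2+R\int_{\partial B_R}|\partial_\varphi U|^2. \qedhere \]
\end{proof}

Identity \eqref{eq:ang} is the balance of angular momentum. Its first term is the amount given up by the shrinking core, and its second term is the radiated flux.

\subsection{Removing the correction -- the binary}
Let $F:=f(U)+H$. Then $|F|\lesssim\la d\ra^{-5}$ on $B_{2R}$, and $\check F\to W^5$ locally uniformly. We recall that
\[ \int W^5=4\pi\sqrt3,\qquad S:=\int W^6=\int|\nabla W|^2=\tfrac34\sqrt3\,\pi^2. \]

\begin{lemma}[Quadrupole formula]\label{lem:quad}
We have
\[ \int_{\partial B_R}\partial_rU\,\partial_\varphi U=\big(\tfrac{256\pi}5+o(1)\big)\,\omega v^4. \]
\end{lemma}

\begin{proof}
For a function $g$, let $g^\sharp$ be $g$ minus its average over the rotations $\mc R_\theta$. This projection commutes with $\mc K$, and the flux integral does not change if $U$ is replaced by $U^\sharp$. We split $F=F_{\rm in}+F_{\rm out}$ with $F_{\rm in}:=F\mathbf 1_{B_{R/2}}$.

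By \eqref{eq:weights}, $|F_{\rm out}|\lesssim\omega\sigma$. Then \eqref{eq:Kbin} and elliptic estimates show that
\begin{equation}\label{eq:out}
|\mc KF_{\rm out}|+\omega^{-1}|\nabla\mc KF_{\rm out}|\lesssim\omega^2=o(\omega v^2)\quad\text{on }\partial B_R.
\end{equation}

For the inner part, we change variables in the integral defining $\mc K$. Consider first $\omega=1$ and $|b|$ small. Let $|z|\leq\frac1{20}$, and let $|x|$ be near $\frac1{10}$. The curve $\gamma_z(t):=\ell(t)\mc R_{\theta(t)}z$ has speed less than $\frac12$. So the equation $s=|x-\gamma_z(-s)|$ has a unique solution $s>0$, which is smooth in $(x,z,b)$ by the implicit function theorem. The map $z\mapsto y=\gamma_z(-s)$ is the inverse of the smooth map $y\mapsto\mc R_{-\theta(t)}y/\ell(t)$, where $t=-|x-y|$. Hence, for sources supported in $B_{1/20}$, the operator $\mc K$ has a kernel $k(x,z;\alpha,b)$ which is smooth in all variables. Scaling back, we obtain for $x$ near $\partial B_R$
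\begin{equation}\label{eq:in}
(\mc KF_{\rm in})^\sharp(x)=\omega\int k(\omega x,\omega z;\alpha,b/\omega)\,F_{\rm in}^\sharp(z)\,dz.
\end{equation}

The bound $|F|\lesssim\la d\ra^{-5}$ and the local convergence of $\check F$ imply
\begin{gather*}
\int F_{\rm in}\,z_iz_j\,dz=8\pi\sqrt3\,a^2\delta_{i1}\delta_{j1}+o(a^2),\\
\omega^3\int|F_{\rm in}||z|^3dz\lesssim v^3+\omega^2=o(v^2).
\end{gather*}
The first moments vanish because $F_{\rm in}$ is even. For $g\in C^3(\overline{B_{1/20}})$ we have $g^\sharp(0)=0$ and $\partial_1^2g^\sharp(0)=\frac12(\partial_1^2-\partial_2^2)g(0)$. Taylor's formula for $g^\sharp$ therefore gives
\[ \int g(\omega z)F_{\rm in}^\sharp(z)\,dz=2\pi\sqrt3\,v^2(\partial_1^2-\partial_2^2)g(0)+o(v^2)\|g\|_{C^3}. \]
We apply this to \eqref{eq:in} and to its gradient, and use \eqref{eq:out} and $b/\omega\to0$. It follows that, on $|y|=\frac1{10}$ and together with first derivatives,
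\[ \frac{U^\sharp(y/\omega)}{\omega v^2}\to Q(y):=2\pi\sqrt3\,(\partial_{z_1}^2-\partial_{z_2}^2)k(y,z;\tfrac12,0)\big|_{z=0}. \]

The kernel $k(\cdot,z;\frac12,0)$ is the retarded potential, at time $0$, of the unit point source moving along $\mc R_tz$. So $Q$ is the retarded potential at time $0$ of the source $2\pi\sqrt3\,\Re[e^{-2it}(\partial_1+i\partial_2)^2\delta_{x=0}]$. That is,
\[ Q(y)=\frac{\sqrt3}2\,\Re\Big[(\partial_1+i\partial_2)^2\frac{e^{2i|y|}}{|y|}\Big]. \]
Since $\Delta Q=\partial_\varphi^2Q$ for $y\neq0$, the integral of $\partial_rQ\,\partial_\varphi Q$ over a sphere about the origin does not depend on the radius. In spherical coordinates,
\[ Q=-2\sqrt3\,r^{-1}\sin^2\vartheta\,\cos(2\varphi+2r)+O(r^{-2}), \]
and this expansion may be differentiated. The integral thus equals $24\int_{\mathbb S^2}\sin^4\vartheta=\frac{256\pi}5$. Undoing the scaling proves the lemma.
\end{proof}

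Let $\Lambda_\xi:=\frac12+(x-\xi)\cdot\nabla$, and define
\[ \mu_0:=\int_{|x-\xi|<a}H\,\Lambda_\xi U,\qquad\mu_1:=(H|\Lambda U),\qquad\mu_2:=(H|\partial_\varphi U). \]

\begin{lemma}\label{lem:mu}
Uniformly in the parameters,
\[ \Big(\frac{\mu_0}\eps,\frac{\mu_1}\eps,\frac{\mu_2}{\omega v^4}\Big)\to
\Big(\frac{3\pi}{a_0}-\frac S{12},\ \frac{2S}3v_0^2-\frac S6,\ \frac{2S}3\frac{a_0}{\Omega_0v_0^3}-\frac{256\pi}5\Big). \]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:grad} and $r\leq d+a$, we have $I\lesssim R+a^3\simeq\eps^{-3}$ and $|\partial_\varphi U|\lesssim a\la d\ra^{-2}+\la d\ra^{-1}$. Note that $R=o(a^2)$ and that $a^{-1}\partial_\varphi U$ converges to $\partial_2W$ in the local picture. Hence
\[ a^{-2}\int_{B_R}|\partial_\varphi U|^2\to2\int|\partial_2W|^2=\frac{2S}3,\qquad\int_{B_R}f(U)U\to2S. \]
The error terms in \eqref{eq:poho} are $O(\eps^{5/2})$ and $O(1/R)=O(\eps^{3/2})$. This gives the limit of $\mu_1/\eps$.

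The last two terms in \eqref{eq:ang} are $O(\eps^4)$ and $O(\eps^5)$, whereas $\omega v^4\simeq\eps^{7/2}$. Moreover, $\alpha\to\frac12$ and $ba^2/v^4=a_0/(\Omega_0v_0^3)$. Lemma \ref{lem:quad} now gives the third limit.

For $\mu_0$, we test $H=PU-f(U)$ with $\Lambda_\xi U$ on the ball $|x-\xi|<a$. As before, the nonlinearity contributes $-S\eps/12+o(\eps)$, and the terms with a factor $b$ contribute $O(b\omega a^3)=o(\eps)$. On this ball, $a^{-2}|\partial_\varphi^2U\,\Lambda_\xi U|\lesssim\la d\ra^{-4}$. By dominated convergence, the term $\omega^2\partial_\varphi^2U$ contributes
\[ v^2\Big(\int\partial_2^2W\,\Lambda W+o(1)\Big)=v^2\Big(-\frac13\int W^5\Lambda W+o(1)\Big)=o(\eps). \]

It remains to evaluate the boundary term \eqref{eq:bdry} for the sphere $|x-\xi|=a$. Put $h_\eps(y):=aU(ay)$. It is bounded by $C\operatorname{dist}(y,\{\pm e_1\})^{-1}$ on $B_{2R/a}$, and these balls exhaust $\R^3$. It solves the equation $Ph_\eps=a^3F(a\,\cdot)$, where $(\omega,b)$ is replaced by $(a\omega,ab)=o(1)$ in the definition of $P$. The right-hand side converges weakly to $4\pi\sqrt3(\delta_{e_1}+\delta_{-e_1})$. By Lemma \ref{lem:grad} and Liouville's theorem,
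\[ h_\eps\to h:=\frac{\sqrt3}{|y-e_1|}+\frac{\sqrt3}{|y+e_1|}\quad\text{in }C^1_{\rm loc}(\R^3\setminus\{\pm e_1\}). \]
Since $h$ is harmonic away from $\pm e_1$, the expression \eqref{eq:bdry} for $h$ is the same on all spheres about $e_1$ of radius less than $2$. Letting the radius tend to zero, we find the value $2\pi\cdot\sqrt3\cdot\frac{\sqrt3}2=3\pi$. So the boundary term for $U$ equals $(3\pi+o(1))/a$, which gives the first limit.
\end{proof}

\begin{lemma}\label{lem:binary}
For every small $\eps$ there are parameters for which $H=0$. They can be chosen such that $(a_0,v_0,\Omega_0)\to(\frac{16\sqrt3}\pi,\frac12,\frac{15}4)$ as $\eps\to0$.
\end{lemma}

\begin{proof}
The limit map in Lemma \ref{lem:mu} has exactly one zero in the parameter box, namely the stated point. This point is interior, and the Jacobian there is triangular with nonzero diagonal. The $\mu_j$ are continuous by Lemma \ref{lem:reg}. By the stability of the Brouwer degree, they have a common zero for small $\eps$, and these zeros converge to the stated point.

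By symmetry,
\[ \mu_1=2\mu_0+2a\int_{|x-\xi|<a}H\,\partial_1U,\qquad\mu_2=2\int_{|x-\xi|<a}H\,\partial_\varphi U. \]
At a common zero, $\sum c_j\tilde Z_j$ is therefore orthogonal to the local pictures of $\Lambda_\xi U$, $\partial_1U$, and $a^{-1}\partial_\varphi U$. On $|z|\leq2$, these converge uniformly to the three functions $Z_k$. Since $(\tilde Z_j|Z_k)$ is invertible, all $c_j$ vanish.
\end{proof}

\subsection{Removing the correction -- the ring}
Here the radiation is exponentially small and we only determine its sign. We use Kato's theorem \cite{Ka59} in the following form. Let $k>0$ and let $V$ be real-valued and continuous with $V=o(1/r)$. Then every $L^2$ solution of $\Delta U+(k^2+V)U=0$ outside a ball vanishes near infinity.

\begin{lemma}\label{lem:flux}
If $m$ is large and $b=0$, then $(H|\partial_\varphi U)<0$.
\end{lemma}

\begin{proof}
For $b=0$, the operator $\mc K$ acts on symmetric functions as convolution with $e^{ikr}/(4\pi r)$, where $k:=m\omega$. We have
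\[ U=\mc KG+\mc K(qU),\qquad q:=(1-\zeta)|U|^{p-1}=o(1)\la x\ra^{-2}, \]
with $G$ as in the proof of Lemma \ref{lem:reg}. The map $\phi\mapsto\mc K(q\phi)$ is a contraction on both $\la x\ra^{-\alpha}L^\infty$ and $\la x\ra^{-9/10}L^\infty$.

We now fix $m$ and let $r\to\infty$. The Neumann series shows that $U=O(r^{-9/10})$. So $F:=f(U)+H$ is $O(r^{-9/2})$, hence $U=O(r^{-1})$, and hence $F=O(r^{-5})$. We split the convolution at $|y|=r^{1/2}$ and expand the kernel in the inner region. This gives
\[ U=\frac{e^{ikr}}rg\Big(\frac xr\Big)+O\Big(\frac{\log r}{r^2}\Big),\qquad
\partial_rU=ik\frac{e^{ikr}}rg\Big(\frac xr\Big)+O\Big(\frac{\log r}{r^2}\Big), \]
where $g(e):=\frac1{4\pi}\int e^{-ike\cdot y}F(y)\,dy$. Letting the radius tend to infinity in \eqref{eq:ang}, we obtain
\[ (H|\partial_\varphi U)=-mk\int_{\mathbb S^2}|g|^2. \]

Suppose that $g\equiv0$. Then $U\in L^2(\R^3)$. On the connected set $\{d>2\}$ we have $\Delta U+(k^2+|U|^{p-1})U=0$. By Kato's theorem and unique continuation, $U$ vanishes on this set. This contradicts $\check U\to W>0$.
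\end{proof}

\begin{lemma}\label{lem:ring}
For every large $m$ there are parameters with $b>0$ for which $H=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:grad} and dominated convergence, for $s=2$ and $s=p+1$,
\[ \int_{B_R}|U|^s=2\pi a\Big(\int_{\R^2}W^s+o(1)\Big). \]
The Pohozaev identity in the plane gives $\int W^{p+1}=\frac{p+1}2\int W^2$. The quantity $I$ is bounded by a power of $m$. By \eqref{eq:kappa}, all boundary integrals in Lemma \ref{lem:balance} are bounded by a power of $m$ times $e^{-2\kappa m}$. Since $\partial_\varphi U=imU$ and $\omega^2m^2=v^2/(1-v^2)$, identity \eqref{eq:poho} becomes
\[ (H|\Lambda U)=2\pi a\Big(\int W^2\Big)\Big(\frac{v^2}{1-v^2}-\frac{p-5}4+o(1)\Big). \]
For all $b\in[0,e^{-\kappa m}]$, this is negative at $v=v_-$ and positive at $v=v_+$.

At $b=e^{-\kappa m}$, the first term in \eqref{eq:ang} is comparable to $m^2e^{-\kappa m}$ and dominates the others. Thus $(H|\partial_\varphi U)$ is positive there. It is negative at $b=0$ by Lemma \ref{lem:flux}. Both functions are continuous by Lemma \ref{lem:reg}. The Poincar\'e--Miranda theorem provides a common zero, and necessarily $b>0$.

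At this zero, $\sum c_j\tilde Z_j$ is orthogonal in $L^2(\R^2)$ to the local pictures of $a^{-1}\Lambda U$ and $iU$, each multiplied by $1+z_1/a$. On $|z|\leq2$, these converge uniformly to $\partial_1W$ and $iW$. Hence all $c_j$ vanish.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{thm:real} and \ref{thm:complex}]
Choose the parameters by Lemma \ref{lem:binary} or Lemma \ref{lem:ring}. Then $b>0$ and $PU=f(U)$. For the binary, $U$ is positive by \eqref{eq:pos}. So in both cases $U^{[\alpha]}$ solves Eq.~\eqref{eq:main}, and \eqref{eq:rescale} defines a solution of the form \eqref{eq:spiral}. Since $b>0$, we have $n\simeq_b\nu\simeq_b1/b-t+|x|$. Lemma \ref{lem:reg} therefore gives \eqref{eq:symbol} and the stated regularity.

After rescaling, the core lies on the sphere $|y|=ab$, which is contained in $B_1$. For the ring, $\partial_\varphi U=imU\neq0$ on the core. For the binary, $U(\xi)\to1$ while $U(\mc R_{\pi/2}\xi)\to0$. Thus $\partial_\varphi\Psi\not\equiv0$ in $B_1$.

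The asymptotics of $\Omega$ and $a$ in Theorem \ref{thm:real} are those of Lemma \ref{lem:binary}. The uniform convergence of the profile follows from $\check U\to W$ and $U\lesssim\varrho\lesssim\la d\ra^{-\alpha}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} and Theorem \ref{thm:qual}]
(1) We take the data $\chi(r/L)\psi^*[0]$ with $L$ large. For $r\geq L/2$ they agree with
\[ \chi(r/L)\big(1-\chi(4r/L)\big)\psi^*[0]. \]
By \eqref{eq:symbol}, the latter data tend to zero in $C^3\times C^2$ as $L\to\infty$. By Kirchhoff's formula and iteration, they have a bounded classical solution $\tilde\psi$ on $[0,1]\times\R^3$. Finite speed of propagation gives $\tilde\psi=\psi^*$ for $L/2+1\leq r\leq L-1$ and $0\leq t<1$. The required solution is $\psi^*$ for $r\leq3L/4$ and $\tilde\psi$ for $r\geq3L/4$. This proves (1), and Theorem \ref{thm:qual} follows with $T=1$.

(2) Let $\mc H:=H^2\times H^1(B_1)$ and $\lambda:=e^{-2\pi/\Omega}$. The nonlinearity is a $C^2$ map from $H^2$ to $H^1$. So for data near $\psi^*[0]$ in $\mc H$, energy estimates give a solution $\psi$ in the lightcone up to time $1-\lambda$, and the map
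\[ \mc M:\psi[0]\mapsto\big(\lambda^\alpha\psi(1-\lambda,\lambda\,\cdot),\ \lambda^{\alpha+1}\partial_t\psi(1-\lambda,\lambda\,\cdot)\big) \]
is $C^2$ near its fixed point $\psi^*[0]$.

By Duhamel's formula, its derivative at the fixed point is $D=D_0+D_1$. Here $D_0$ is the corresponding map for the free wave equation. The operator $D_1$ is bounded from $\mc H$ to $H^3\times H^2(B_1)$, and so it is compact on $\mc H$. By the local energy inequality for the spatial derivatives, $D_0$ contracts the seminorm
\[ \big(\|\nabla^2g_1\|_{L^2}^2+\|\nabla g_2\|_{L^2}^2\big)^{1/2} \]
by the factor $\lambda^{\alpha+1/2}$. This seminorm is an equivalent norm on the quotient of $\mc H$ by a finite-dimensional $D_0$-invariant subspace. Hence the essential spectral radius of $D$ is at most $\lambda^{\alpha+1/2}$.

Choose $\beta\in(0,\alpha+\frac12)$ such that $D$ has no spectrum on the circle of radius $\lambda^\beta$. The spectral projection $\mc P$ for the exterior of this circle has finite rank. Put $\mc N(h):=\mc M(\psi^*[0]+h)-\psi^*[0]-Dh$. For small $h^s\in\ker\mc P$, consider the Lyapunov--Perron equation
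\[ h_j=D^jh^s+\sum_{i<j}D^{j-1-i}(1-\mc P)\mc N(h_i)-\sum_{i\geq j}D^{j-1-i}\mc P\mc N(h_i),\qquad i,j\geq0. \]
Its right-hand side is a contraction on a small ball with respect to the norm $\sup_j\lambda^{-\beta j}\|h_j\|_{\mc H}$. The solution satisfies $h_{j+1}=Dh_j+\mc N(h_j)$, and $h^s\mapsto\psi^*[0]+h_0$ parametrizes a Lipschitz graph over a neighborhood of zero in $\ker\mc P$. For data on this graph, the claimed estimate holds at the times $1-\lambda^j$. It extends to the intermediate times by the Lipschitz dependence of the solution on its data.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMN03} A. Ambrosetti, A. Malchiodi, and W.-M. Ni, \emph{Singularly perturbed elliptic equations with symmetry: existence of solutions concentrating on spheres, Part I}, Comm. Math. Phys. 235 (2003).

\bibitem{AM01} C. Antonini and F. Merle, \emph{Optimal bounds on positive blow-up solutions for a semilinear wave equation}, Int. Math. Res. Not. 2001, no. 21.

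\bibitem{BHS07} R. Beig, J. M. Heinzle, and B. G. Schmidt, \emph{Helically symmetric $N$-particle solutions in scalar gravity}, Phys. Rev. Lett. 98 (2007).

\bibitem{BE91} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).

\bibitem{BCT04} P. Bizo\'n, T. Chmaj, and Z. Tabor, \emph{On blowup for semilinear wave equations with a focusing nonlinearity}, Nonlinearity 17 (2004).

\bibitem{BMW07} P. Bizo\'n, D. Maison, and A. Wasserman, \emph{Self-similar solutions of semilinear wave equations with a focusing nonlinearity}, Nonlinearity 20 (2007).

\bibitem{BT17} Z. Bradshaw and T.-P. Tsai, \emph{Rotationally corrected scaling invariant solutions to the Navier--Stokes equations}, Comm. Partial Differential Equations 42 (2017).

\bibitem{CGNT07} S.-M. Chang, S. Gustafson, K. Nakanishi, and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007).

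\bibitem{CHS26} X. Chen, J. Holmer, and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

\bibitem{Ch93} M. W. Choptuik, \emph{Universality and scaling in gravitational collapse of a massless scalar field}, Phys. Rev. Lett. 70 (1993).

\bibitem{Co18} C. Collot, \emph{Type II blow up manifolds for the energy supercritical semilinear wave equation}, Mem. Amer. Math. Soc. 252 (2018).

\bibitem{DD21} W. Dai and T. Duyckaerts, \emph{Self-similar solutions of focusing semi-linear wave equations in $\mathbb R^N$}, J. Evol. Equ. 21 (2021).

\bibitem{dPFM03} M. del Pino, P. Felmer, and M. Musso, \emph{Two-bubble solutions in the super-critical Bahri--Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003).

\bibitem{DS14} R. Donninger and B. Sch\"orkhuber, \emph{Stable blow up dynamics for energy supercritical wave equations}, Trans. Amer. Math. Soc. 366 (2014), arXiv:1207.7046.

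\bibitem{DS16} R. Donninger and B. Sch\"orkhuber, \emph{On blowup in supercritical wave equations}, Comm. Math. Phys. 346 (2016).

\bibitem{GK85} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{GHW} I. Glogi\'c, D. Hilditch, and D. Wallauch, \emph{Existence and stability of discretely self-similar blowup for a wave maps type equation}, preprint.

\bibitem{GS21} I. Glogi\'c and B. Sch\"orkhuber, \emph{Co-dimension one stable blowup for the supercritical cubic wave equation}, Adv. Math. 390 (2021).

\bibitem{HZ13} M. A. Hamza and H. Zaag, \emph{Blow-up results for semilinear wave equations in the superconformal case}, Discrete Contin. Dyn. Syst. Ser. B 18 (2013).

\bibitem{Jo79} F. John, \emph{Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math. 28 (1979).

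\bibitem{Ka26} I. Kadar, \emph{Smooth finite time singularity formation without quantization}, arXiv:2603.14985.

\bibitem{KL26} I. Kadar and W. Li, \emph{Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations}, arXiv:2602.02715.

\bibitem{Ka59} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959).

\bibitem{KSV14} R. Killip, B. Stovall, and M. Vi\c san, \emph{Blowup behaviour for the nonlinear Klein--Gordon equation}, Math. Ann. 358 (2014).

\bibitem{KST09} J. Krieger, W. Schlag, and D. Tataru, \emph{Slow blow-up solutions for the $H^1(\mathbb R^3)$ critical focusing semilinear wave equation}, Duke Math. J. 147 (2009).

\bibitem{Kw89} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$}, Arch. Rational Mech. Anal. 105 (1989).

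\bibitem{MZ03} F. Merle and H. Zaag, \emph{Determination of the blow-up rate for the semilinear wave equation}, Amer. J. Math. 125 (2003).

\bibitem{MZ07} F. Merle and H. Zaag, \emph{Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension}, J. Funct. Anal. 253 (2007).

\bibitem{Os24} M. Ostermann, \emph{Stable blowup for focusing semilinear wave equations in all dimensions}, arXiv:2304.08187.

\bibitem{Pe64} P. C. Peters, \emph{Gravitational radiation and the motion of two point masses}, Phys. Rev. 136 (1964).

\bibitem{RT19} M. Reiterer and E. Trubowitz, \emph{Choptuik's critical spacetime exists}, Comm. Math. Phys. 368 (2019).

\bibitem{Ta16} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE 9 (2016).

\bibitem{Za26} H. Zaag, \emph{Soliton resolution at blow-up for the subconformal nonlinear wave equation}, arXiv:2609.17245.

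\end{thebibliography}

\end{document}
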